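\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\vp}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{prb}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{stp}{Step}
\numberwithin{equation}{section}

\begin{document}

\title{Remarks on the theorems of Nikishin and Stein\\ in non-commutative $L_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Nikishin's factorization theorem for von Neumann algebras with a
finite trace: every continuous linear map $u$ from a quasi-Banach space of
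type $r$ into the measurable operators has the form $u(x)=hv(x)+v(x)h$, with
$v$ bounded into weak $L_r$. A semi-finite version yields Rosenthal's theorem
for $0<p<1$ and arbitrary von Neumann algebras: a closed subspace of a
non-commutative $L_p$-space either contains $\ell_p$ or embeds into a
non-commutative $L_q$-space with $q>p$. We then turn to maximal operators.
Nikishin's theorem and Sawyer's principle hold for sequences of positive maps
on $L_p$, $1\le p<\infty$. Without positivity the maximal form of Nikishin's
theorem is false. Nevertheless Stein's principle holds for almost uniform
convergence when $1\le p\le 2$.
\end{abstract}

2020 MSC 46L51, 46L52, 46A16, 46B07, 47A35
\bigskip

The theorems of Stein \cite{St}, Sawyer \cite{Sa} and Nikishin \cite{N}
explain why weak type inequalities are unavoidable in harmonic analysis and
ergodic theory. Under mild assumptions, an operator that is merely continuous
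in measure satisfies such an inequality outside a small set, and the small set
disappears if the operator is translation invariant. Since Maurey's work
\cite{Ma}, the same phenomenon has been part of Banach space theory, where it
is closely tied to Rosenthal's theorem \cite{Ro} on subspaces of $L_p$.

In non-commutative $L_p$ the linear theory is well developed for $p\ge1$.
Pisier \cite{P1} obtained factorizations through interpolation spaces, and
Junge and Parcet \cite{JP} proved Rosenthal's theorem for $1\le p<2$ (see also
\cite{Ran} for the semi-finite case). Junge and Parcet point to the lack of
Nikishin type results as a main obstacle, and get around it by working in the
dual space. This is no longer possible when $p<1$. In that range Pisier and
Ricard \cite{PR} proved the Khintchine inequalities and a factorization for
maps defined on a Hilbert space. To our knowledge Rosenthal's theorem for
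$p<1$, Nikishin's theorem itself (the case $p=0$), and the principles of Stein
and Sawyer have remained open.

Let us recall the commutative argument. Suppose $X$ has type $r$ and
$u\colon X\to L_0(\PP)$ is continuous. By L\'evy's inequality, the functions
$\max_i|u(x_i)|$ with $\sum\|x_i\|^r\le1$ are bounded in measure. Fix
$\lambda$ large, and take a maximal family of disjoint sets $A_i$ such that
$|u(x_i)|>\lambda$ on $A_i$ for some $x_i$ with $\|x_i\|^r\le\PP(A_i)$. Their
union is small, and on its complement $u$ is of weak type $r$. For operators
one has to cut on both sides. An estimate for $eu(x)e$ is not convex in the
projection $e$, and an arbitrarily small rotation of $e$ can destroy it. So
neither exhaustion by spectral projections nor the Hahn--Banach theorem
applies directly.

Two of our arguments resemble Pisier's version \cite{P2} of Maurey's extrapolation
principle. There a change of density, acting on both sides, moves the problem
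to an exponent where an estimate is available. One then interpolates, finds
the unknown quantity on both sides of an inequality, and divides. A similar
scheme with the exponents $0<2<4$ gives a substitute for L\'evy's
inequality, and we use a self-improving inequality, with the best weak type constant as the
unknown, for Stein's principle. In \cite{P2} the density may depend on the
finite sequence under consideration. The main new difficulty is to find one
density for all $x\in X$, when not even $\log(1+|u(x)|)$ need be integrable.

Nikishin's theorem is proved in \S\ref{s1}, apart from one step which is
postponed to the Appendix. Rosenthal's theorem follows in \S\ref{s2}. In
\S\ref{s3} we treat sequences of positive maps and show that positivity cannot
be dropped. Stein's principle for almost uniform convergence is in
\S\ref{s4}. We do not know whether it holds for \emph{bilateral} almost
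uniform convergence of maps that are not positive.

\section{The case of a single operator}\label{s1}

Let $M$ be a von Neumann algebra with a normal, faithful, semi-finite trace
$\tau$, and let $L_0(\tau)$ be the algebra of $\tau$-measurable operators, with
the topology of convergence in measure. We use the elementary facts in
\cite{FK} without comment. For $y\in L_0(\tau)$, $Y\subset L_0(\tau)$ and
$\lambda>0$, put
\[
d(y,\lambda)=\tau\big(1_{(\lambda,\infty)}(|y|)\big),\qquad
D(Y,\lambda)=\inf\{\tau(1-f): \|fyf\|\le\lambda\ \ \forall y\in Y\},
\]
where $f$ runs over the projections of $M$. For non-zero $c\in M$ we have
\begin{equation}\label{basic}
d(y,\lambda)\le 2D(\{y\},\lambda),\qquad
D(c^*Yc,\|c\|^2\lambda)\le D(Y,\lambda).
\end{equation}
For the first inequality write $y=fyf+(1-f)y+fy(1-f)$. For the second, replace
$f$ by the projection onto the kernel of $(1-f)c$.

We write $(\vp_i)$ for independent random signs. A complex quasi-Banach space
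$X$ has \emph{type} $r$, $0<r\le2$, if there is $T$ such that
$(\E\|\sum\vp_ix_i\|^2)^{1/2}\le T(\sum\|x_i\|^r)^{1/r}$ for all finite
sequences in $X$. A linear map $u\colon X\to L_0(\tau)$ is continuous iff
$\sup_{\|x\|\le1}d(u(x),\lambda)\to0$ as $\lambda\to\infty$.

\begin{thm}\label{main}
Let $X$ have type $r$ and let $u\colon X\to L_0(\tau)$ be linear and
continuous.
\begin{itemize}
\item[\rm(i)] For each $\vp>0$ there are a projection $e\in M$ with
$\tau(1-e)\le\vp$ and a constant $C$ such that
\[
d(eu(x)e,\lambda)\le C\lambda^{-r}\qquad(\|x\|\le1,\ \lambda\ge C).
\]
\item[\rm(ii)] If $\tau$ is finite, there are $h\in L_0(\tau)_+$ and a bounded
linear map $v\colon X\to L_{r,\infty}(\tau)$ such that
\[
u(x)=hv(x)+v(x)h\qquad(x\in X).
\]
\end{itemize}
\end{thm}

We first describe the plan. Fix $0<r<\infty$ and a collection $\cF$ of finite
sets of self-adjoint elements of $L_0(\tau)$. An \emph{admissible set} is a
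finite union
\[
Z=\bigcup t_iY_i,\qquad Y_i\in\cF,\quad t_i\ge0,\quad w(Z):=\sum t_i^r\le1.
\]
It always comes with such a representation, and an \emph{extension} of $Z$ is
obtained by adding terms. The empty set is admissible. For a projection $e$
let
\[
\omega(\lambda)=\sup_Z D(Z,\lambda),\qquad
\omega_e(\lambda)=\sup_Z D(eZe,\lambda),
\]
the suprema being over admissible sets. By \eqref{basic}, $\omega_e$ decreases
when $e$ decreases. There are three steps, and only the first involves $u$.

\begin{stp}\label{st1}
Under the assumptions of Theorem \ref{main}, let $\cF$ consist of the
singletons $\{\re u(x)\}$, $\|x\|\le1$. Then $\omega(\lambda)\to0$ as
$\lambda\to\infty$.
\end{stp}

\begin{stp}\label{st2}
There is $L\ge1$, depending only on $r$, with the following property. If
$\omega$ tends to $0$ at infinity and $\omega(\lambda)<\vp$, then there is a
projection $e$ such that
\[
\tau(1-e)\le50\vp\quad\text{and}\quad \omega_e(L\lambda)<\vp/2.
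\]
\end{stp}

\begin{stp}\label{st3}
If $\omega(L^j\lambda)<2^{-j}\vp$ for all $j\ge0$, then there is a projection
$e$ such that $\tau(1-e)\le C_r\vp$ and
\[
D(eYe,32\lambda/t)\le C_r\vp\, t^r\qquad(Y\in\cF,\ 0<t^r\le1/2).
\]
\end{stp}

Start from $\omega(\lambda)<\vp$, and apply Step \ref{st2} repeatedly, each
time to the collection compressed by the infimum of the projections already
found. The infimum $e$ of all these projections satisfies
$\tau(1-e)\le100\vp$ and $\omega_e(L^j\lambda)<2^{-j}\vp$ for all $j$. Now
apply Step \ref{st3} to $e\cF e$ and take one more infimum. We obtain:

\begin{pro}\label{crit}
Let $0<r<\infty$ and assume that $\omega$ tends to $0$ at infinity. For each
$\vp>0$ there are a projection $e$ with $\tau(1-e)\le\vp$ and a constant $C$
such that $D(eYe,\lambda)\le C\lambda^{-r}$ for all $Y\in\cF$ and
$\lambda\ge C$.
\end{pro}

Step \ref{st1} rests on the next lemma. It is a weak form, for $p=0$, of the
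lower Khintchine inequality; for $p>0$ see \cite{PR,Cad}. The density comes
from the equation for the resolvent of an operator valued semicircular
element, whose solvability is due to Helton, Rashid Far and Speicher
\cite{HRS}.

\begin{lem}\label{levy}
Let $y_1,\dots,y_n\in L_0(\tau)$ be self-adjoint and $S=\sum\vp_iy_i$. If
$\PP\{d(S,1/2)>\vp\}\le1/96$, then $D(\{y_1,\dots,y_n\},2)\le96\vp$.
\end{lem}

\begin{proof}
After compressing by a projection whose complement has arbitrarily small
trace, we may assume $y_i\in M$. Let $R=\|\sum y_i^2\|$. The map
$\Phi(a)=(1+\sum y_iay_i)^{-1}$ preserves the set of $a$ with
$(1+R)^{-1}\le a\le1$. On this set, $a\le(1+s)a'$ with $s\ge0$ implies
$\Phi(a')\le(1+\frac{sR}{1+R})\Phi(a)$. Hence the iterates of $\Phi$ converge
in norm to a fixed point $a$. The operators $v_i=a^{1/2}y_ia^{1/2}$ satisfy
\[
\sum v_i^2=1-a.
\]
In particular $\|v_i\|\le1$, so that $\|ey_ie\|\le2$ for $e=1_{(1/2,1]}(a)$.

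Let $q\le1-e$ be a projection of finite trace and
$V=a^{1/2}Sa^{1/2}q=\sum\vp_iv_iq$. Then
$\E\|V\|_2^2=\tau(q(1-a))\ge\tau(q)/2$. Both $\sum qv_i^2q$ and
$\sum v_iqv_i$ are positive contractions of trace at most $\tau(q)$.
Expanding the fourth power gives
\[
\E\|V\|_4^4\le\Big\|\sum qv_i^2q\Big\|_2^2+2\Big\|\sum v_iqv_i\Big\|_2^2
\le3\tau(q).
\]
Since $|V|$ is supported by $q$, H\"older's inequality yields
\[
\tau(q)/2\le\E\|V\|_2^2\le\tau(q)/4+(\E\, d(V,1/2))^{1/2}(3\tau(q))^{1/2}.
\]
Dividing, we find $\tau(q)\le48\,\E\, d(V,1/2)$. But
$d(V,1/2)\le\min\{\tau(q),d(S,1/2)\}$, so $\tau(q)\le48\vp+\tau(q)/2$. Since
$q$ is arbitrary, $\tau(1-e)\le96\vp$.
\end{proof}

\begin{proof}[Proof of Step \ref{st1}]
Given $\vp>0$, choose $\lambda$ such that $d(\re u(x),\lambda)\le\vp$ whenever
$\|x\|\le10T$. If $\sum\|x_i\|^r\le1$, then $\|\sum\vp_ix_i\|\le10T$ with
probability at least $99/100$. The lemma, applied to
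$y_i=\re u(x_i)/(2\lambda)$, gives $\omega(4\lambda)\le96\vp$.
\end{proof}

For the other two steps we need some notation. Our ``densities'' form the set
$\cD$ of all $a\in M$ such that $0\le a\le1$ and the support of $1-a$ has
finite trace. Finitely many densities are equal to $1$ outside a common
projection of finite trace, so computations involving only densities take
place in a finite algebra. An injective density has its inverse in
$L_0(\tau)$.

Let $Z$ be a set of self-adjoint operators. A pair $(a,b)$ in $M_+$
\emph{controls} $Z$ if
\[
\|a^{1/2}yb^{1/2}\|\le1\qquad(y\in Z).
\]
Then so do $(b,a)$ and $(ta,b/t)$ for $t>0$. If $b$ is invertible in
$L_0(\tau)$, the condition reads $yay\le b^{-1}$. Let
$b:b'=(b^{-1}+b'^{-1})^{-1}$ denote the parallel sum. Adding two such
inequalities we see that, for operators invertible in $L_0(\tau)$,
\begin{equation}\label{rule}
\text{if $(a,b)$ and $(a',b')$ control $Z$, so do $(a+a',\,b:b')$ and
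$(a:a',\,b+b')$.}
\end{equation}

Let $\cD_2$ be the set of injective $a\in\cD$ with $\log a\in L_2(\tau)$. Put
\[
a\#a'=a^{1/2}(a^{-1/2}a'a^{-1/2})^{1/2}a^{1/2},\qquad
\rho(a,a')=\|\log(a^{1/2}a'^{-1}a^{1/2})\|_2 .
\]
We need the following known properties of the geometric mean.

\begin{lem}\label{geom}
Let $a,a'\in\cD_2$ and $m=a\#a'$. Then $m\in\cD_2$ and
\begin{equation}\label{npc}
4\|\log m\|_2^2+\max\{\rho(a,a'),\|\log a-\log a'\|_2\}^2
\le2\|\log a\|_2^2+2\|\log a'\|_2^2 .
\end{equation}
If $(a,a)$ and $(a',a')$ control $Z$, so does $(m,m)$.
\end{lem}

\begin{proof}
On the boundedly invertible positive elements of a finite algebra, $\rho$ is
invariant under $a\mapsto g^*ag$ for invertible $g$, and
$\|\log a-\log a'\|_2\le\rho(a,a')$ \cite{AL}. Assume first that $a,a'$ have
bounded inverses, and let $s=m^{-1/2}am^{-1/2}$. Then
$m^{-1/2}a'm^{-1/2}=s^{-1}$. Hence $\rho(a,a')=2\|\log s\|_2$ and
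\[
\|\log a\|_2=\rho(m^{-1},s)\ge\|\log m+\log s\|_2,\qquad
\|\log a'\|_2\ge\|\log m-\log s\|_2 .
\]
The parallelogram identity gives \eqref{npc}. In general, apply this to
$\max(a,1/n)$ and $\max(a',1/n)$. All the operators involved converge in
measure, and Fatou's lemma applies to the left side.

For the last assertion let $a_1=(a+a')/2$ and $b_1=2(a:a')$, and then
$a_{n+1}=(a_n+b_n)/2$ and $b_{n+1}=2(a_n:b_n)$. By \eqref{rule} and symmetry,
each pair $(a_n,b_n)$ controls $Z$. Functional calculus in
$a^{-1/2}a'a^{-1/2}$ shows that both sequences tend to $m$ in measure.
\end{proof}

\begin{proof}[Proof of Step \ref{st3}]
By homogeneity let $\lambda=1/4$. For admissible $Z$ define
\[
F(Z)=\inf\{\|\log a\|_2^2: a\in\cD_2,\ (a,a)\text{ controls }Z\}.
\]
The assumption provides projections $f_j\uparrow1$ such that
$\tau(1-f_j)\le2^{1-j}\vp$ and $\|f_jyf_j\|\le L^j/4$ for $y\in Z$. Let
$q_0=f_0$, $q_j=f_j-f_{j-1}$ and $a=\sum(2L)^{-2j}q_j$. Then
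\[
\|a^{1/2}ya^{1/2}\|\le\tfrac14\sum_{j,k\ge0}(2L)^{-j-k}L^{\max(j,k)}\le1,
\]
and $\|\log a\|_2^2\le\sum_{j\ge1}(2j\log 2L)^22^{2-j}\vp$. So $F(Z)\le K/2$
for all admissible $Z$, where $K=c_r\vp$.

We now run the exhaustion argument on $J(Z)=F(Z)-Kw(Z)$. Let $Z_0=\emptyset$.
Choose an admissible extension $Z_k$ of $Z_{k-1}$ such that
$J(Z_k)\ge J(Z_{k-1})$ and $J(Z_k)$ is within $2^{-k}$ of the supremum of $J$
over these extensions. Since $J(Z_k)\ge0$, we have $w(Z_k)\le1/2$. Hence, for
$Y\in\cF$ and $t^r\le1/2$, the set $Z_k\cup tY$ is admissible and
\begin{equation}\label{gain}
F(Z_k\cup tY)\le F(Z_k)+Kt^r+2^{-k}.
\end{equation}
Let $a_k$ attain $F(Z_k)$ up to $2^{-k}$. Suppose $Z'$ is an admissible
extension of $Z_k$ and $a'$ attains $F(Z')$ up to $2^{-k}$. Then $a_k\#a'$ is
a competitor for $F(Z_k)$, so \eqref{npc} gives
\begin{equation}\label{close}
\max\{\rho(a_k,a'),\|\log a_k-\log a'\|_2\}^2\le2(F(Z')-F(Z_k))+2^{2-k}.
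\end{equation}
The sequence $F(Z_k)$ is increasing and bounded. Taking $Z'=Z_l$ with $l>k$,
we see that $\log a_k$ converges in $L_2(\tau)$. Thus $a_k^{1/2}\to a^{1/2}$
in measure, for some $0\le a\le1$ with $\|\log a\|_2^2\le K/2$. The projection
$e=1_{[1/2,1]}(a)$ satisfies $\tau(1-e)\le2K$.

Next take $Z'=Z_k\cup tY$ and $s=a_k^{1/2}a'^{-1}a_k^{1/2}$. By \eqref{gain}
and \eqref{close}, $d(s,3)\le2Kt^r+o(1)$. Since
$-s\le t\,a_k^{1/2}ya_k^{1/2}\le s$ for $y\in Y$, it follows that
\[
D(a_k^{1/2}Ya_k^{1/2},3/t)\le2Kt^r+o(1).
\]
As $Y$ is finite, letting $k\to\infty$ gives
$D(a^{1/2}Ya^{1/2},4/t)\le2Kt^r$. By \eqref{basic} with $c=a^{-1/2}e$, we
conclude that $D(eYe,8/t)\le2Kt^r$.
\end{proof}

Step \ref{st2} is proved in \S\ref{app}.

\begin{proof}[Proof of Theorem \ref{main}]
Since $\operatorname{Im}u(x)=\re u(-ix)$, part (i) follows from Step
\ref{st1}, Proposition \ref{crit} and \eqref{basic}.

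Let $\tau$ be finite. By (i) there are projections $e_k\uparrow1$, with
$e_0=0$, such that $x\mapsto e_ku(x)e_k$ is bounded into $L_{r,\infty}(\tau)$,
say by $C_k$. Put $q_k=e_k-e_{k-1}$, $c_k=2^k(1+C_k)$ and
\[
h=\sum_kc_kq_k,\qquad v(x)=\sum_{j,k}(c_j+c_k)^{-1}q_ju(x)q_k .
\]
The term $(j,k)$ has quasi-norm at most $2^{-\max(j,k)}\|x\|$, and
$L_{r,\infty}(\tau)$ is $p$-normable for some $p>0$. So $v$ is bounded.
Finally $q_j(hv(x)+v(x)h)q_k=q_ju(x)q_k$ for all $j,k$.
\end{proof}

\begin{rem}
For $r<2$ one cannot replace $L_{r,\infty}$ by $L_r$, even in the commutative
case. Consider the map that sends the basis of $\ell_r$ to independent
symmetric $r$-stable variables.
\end{rem}

\section{Subspaces of $\pmb{L_p}$ for $\pmb{0\le p<1}$}\label{s2}

Let $N$ be an arbitrary von Neumann algebra, and let $(M,\tau)$ be its crossed
product by a modular group, with the canonical trace. Haagerup's space
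$L_p(N)$ is a subspace of $L_0(\tau)$, and by \cite[Lemma 4.8]{FK}
\begin{equation}\label{haa}
d(x,\lambda)=\lambda^{-p}\|x\|_p^p\qquad(x\in L_p(N),\ \lambda>0).
\end{equation}

\begin{thm}\label{ros}
Let $X$ be a closed subspace of $L_p(N)$, $0<p<1$.
\begin{itemize}
\item[\rm(i)] If $X$ has type $r>p$, there is a projection $e\in M$ such that
$x\mapsto exe$ is an isomorphic embedding of $X$ into $L_q(M,\tau)$ for every
$q\in(p,r)$.
\item[\rm(ii)] Either $X$ contains a subspace isomorphic to $\ell_p$, or $X$
embeds isomorphically into $L_q(M,\tau)$ for some $q>p$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Apply Theorem \ref{main} to the inclusion, with $\vp=1/4$. Let
$\|x\|_p=1$. Then $d(exe,\lambda)$ is at most $\lambda^{-p}$ for all
$\lambda$, and at most $C\lambda^{-r}$ for $\lambda\ge C$. So
$\|exe\|_q^q=\int_0^\infty q\lambda^{q-1}d(exe,\lambda)\,d\lambda$ is bounded.
On the other hand $\|exe\|_q^q\ge d(exe,1)\ge d(x,1)-2\tau(1-e)\ge1/2$.

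(ii) We use three known results, valid for $0<p<1$. An ultrapower of $L_p(N)$
is isometric to the $L_p$-space of a von Neumann algebra \cite{Ray}. In such a
space, $\|x+y\|^p+\|x-y\|^p=2\|x\|^p+2\|y\|^p$ implies $x^*y=xy^*=0$
\cite[Appendix]{RX}. A closed subspace of $L_p(N)$ that contains the spaces
$\ell_p^n$ uniformly contains $\ell_p$ \cite{RX}.

The rest is the usual submultiplicativity argument. Let $b_n$ be the supremum
of $(\E\|\sum_1^n\vp_ix_i\|^2)^{1/2}$ over $x_i\in X$ with
$\sum\|x_i\|^2\le n$. Then $b_{nk}\le b_nb_k$, and $b_n\le n^{1/p}$ because
$X$ is $p$-normed. If $b_n=n^{1/p}$, an ultrapower of $X$ contains unit
vectors $x_1,\dots,x_n$ with $\|\sum\pm x_i\|^p=n$ for all signs. This forces
$\|x_i\pm x_j\|^p=2$ for $i\ne j$. So the $x_i$ are disjoint and span
$\ell_p^n$ isometrically. If this happens for every $n$, then $X$ contains
$\ell_p$.

Otherwise $b_n\le Cn^{1/s}$ for some $s\in(p,2]$ and all $n$. Let $p<r<s$ and
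$\sum\|x_i\|^r\le1$. After reordering, $\|x_i\|\le i^{-1/r}$. Splitting the
sum into dyadic blocks gives
$(\E\|\sum\vp_ix_i\|^2)^{p/2}\le\sum_k(C2^{k/s-k/r})^p<\infty$. So $X$ has
type $r$ and (i) applies.
\end{proof}

Compressions in the crossed product are also used, for a different purpose, in
\cite{HZ}. For $p=0$ we obtain the following.

\begin{cor}
Let $(M,\tau)$ be any von Neumann algebra with a finite trace. A quasi-Banach
space that embeds into $L_0(\tau)$ embeds into $L_q(\tau)$ for some $q>0$. If
it has type $r$, every $q<r$ will do. In particular, a Banach space that
embeds into $L_0(\tau)$ embeds into $L_q(\tau)$ for all $q<1$.
\end{cor}

\begin{proof}
Every quasi-Banach space has some type $r>0$, by the Aoki--Rolewicz theorem.
If $u$ is the embedding, there is $c>0$ with $d(u(x),c)\ge c$ for $\|x\|=1$.
Apply Theorem \ref{main} with $\vp=c/4$ and consider $x\mapsto eu(x)e$.
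\end{proof}

\section{The case of a sequence of positive maps}\label{s3}

In this section and the next, $\tau(1)=1$. Besides $D$ we use its one-sided
version
\[
D_c(Y,\lambda)=\inf\{\tau(1-f): \|yf\|\le\lambda\ \ \forall y\in Y\},
\]
which satisfies $d(y,\lambda)\le D_c(Y,\lambda)$ for $y\in Y$. Recall that
$y_n\to y$ \emph{almost uniformly} if $\|(y_n-y)f\|\to0$ for projections $f$
with $\tau(1-f)$ arbitrarily small. Then $D_c(\{y_n\},\lambda)\to0$ as
$\lambda\to\infty$. \emph{Bilateral} almost uniform convergence is defined
with $f(y_n-y)f$, and it implies $D(\{y_n\},\lambda)\to0$.

\begin{thm}\label{pos}
Let $1\le p<\infty$, and let $T_n\colon L_p(\tau)\to L_0(\tau)$ be positive
continuous linear maps. Assume that $D(\{T_nx\},\lambda)\to0$ as
$\lambda\to\infty$ for each $x\in L_p(\tau)$.
\begin{itemize}
\item[\rm(i)] For each $\vp>0$ there are a projection $e$ with
$\tau(1-e)\le\vp$ and a constant $C$ such that
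\[
D(\{eT_n(x)e\}_{n\ge1},\lambda)\le C\lambda^{-p}\|x\|_p^p
\qquad(x\in L_p(\tau),\ \lambda>0).
\]
\item[\rm(ii)] Suppose the $T_n$ commute with a group of trace preserving
automorphisms whose only common fixed points are the scalars. Then one can
take $e=1$.
\end{itemize}
\end{thm}

We need two standard facts. The first is a form of the Banach principle (see
\cite{GL,CLS}).

\begin{lem}\label{ban}
{\rm(i)} Let $\Delta$ be $D$ or $D_c$. Let $T_n$ be continuous linear maps
from a Banach space into $L_0(\tau)$ with $\Delta(\{T_nx\},\lambda)\to0$ for
each $x$. Then $\Delta(\{T_nx\}_{n\le m},\lambda)\to0$ uniformly in $m$ and
$\|x\|\le1$.

{\rm(ii)} If $D_c(\{y_n\}_{n\le m},\lambda)<\delta$ for all $m$, then
$D_c(\{y_n\}_{n\ge1},\sqrt2\lambda)\le2\delta$.
\end{lem}

\begin{proof}
(i) By Baire's theorem, the closure of $\{x:\Delta(\{T_nx\},k)<\vp\}$ contains
a ball for some $k$. So every $x$ in a ball around $0$ is a limit of
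differences of elements of this set. Hence
$\Delta(\{T_nx\}_{n\le m},2k+1)<3\vp$ for all $m$.

(ii) Let $a$ be a weak$^*$ cluster point of the corresponding projections.
Then $\tau(1-a)\le\delta$. Also $y_nay_n^*\le\lambda^2$ for all $n$, as one
sees by compressing with $1_{[0,k]}(|y_n^*|)$. Take $f=1_{[1/2,1]}(a)\le2a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
It suffices to consider $x\ge0$ with $\|x\|_p\le1$. Since
$\|fyf\|=\|y^{1/2}f\|^2$ for $y\ge0$, Lemma \ref{ban} (ii) reduces both
assertions to estimates for $n\le m$ that are uniform in $m$.

(i) Take $r=p$, and let $\cF$ consist of the sets $\{T_nx\}_{n\le m}$ with $x$
as above. Given such $x_i$ and $\sum t_i^p\le1$, put
$x=(\sum t_i^px_i^p)^{1/p}$. Then $\|x\|_p\le1$, and $t_ix_i\le x$ by operator
monotonicity. Hence $0\le t_iT_nx_i\le T_nx$, and Lemma \ref{ban} (i) shows
that $\omega$ tends to $0$. Now apply Proposition \ref{crit}.

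(ii) Take $e$ and $C$ from (i), with $\tau(e)\ge1/2$, and let $y_n=T_nx$. For
$\alpha$ in the group, apply (i) to $\alpha^{-1}(x)$. We get a projection
$f_\alpha$ with $\tau(1-f_\alpha)\le2C\lambda^{-p}$ such that
$a_\alpha=\alpha(e)f_\alpha\alpha(e)$ satisfies
$y_n^{1/2}a_\alpha y_n^{1/2}\le\lambda$ for all $n$. The element of least norm
in the closed convex hull of the $\alpha(e)$ in $L_2(\tau)$ is invariant, so it
equals $\tau(e)1$. Thus some convex combination $a$ of the $a_\alpha$ satisfies
$\|a-\tau(e)1\|_1\le3C\lambda^{-p}$. For $f=1_{[1/4,1]}(a)\le4a$ we obtain
$\tau(1-f)\le12C\lambda^{-p}$ and $\|fy_nf\|\le4\lambda$.
\end{proof}

\begin{rem}\label{counter}
In the commutative case, (i) holds without positivity when $p\le2$. Here it
does not. Let $M=\bigotimes_kM_{n_k}$ be the hyperfinite $\mathrm{II}_1$
factor, with $n_k=2^k$ and matrix units $e^{k}_{ij}$ in the $k$-th factor.
Identify the Hilbert space $L_2(\tau)$ with $\ell_2$, let $c_k=2^{k^2}$, and
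put
\[
T_{k,j}(x)=c_k\sum_{i\le n_k}x_ie^{k}_{ji}\qquad(j\le n_k).
\]
For fixed $x$ and $k$, these operators have a common right support of trace at
most $2^{-k}$. So for every $x$ the whole sequence tends to $0$ almost
uniformly.

Suppose that $D(\{eT_{k,j}(x)e\},\lambda)\le C\lambda^{-r}$ for some $r>0$,
all $\lambda>0$ and all $\|x\|\le1$. Use this for the first $n_k$ basis
vectors, with $\lambda=c_k/(2n_k)$. We find $f$ with
$\tau(1-f)\le2Cn_k\lambda^{-r}$ such that $g=e\wedge f$ satisfies
$\|ge^{k}_{ii}g\|\le1/(2n_k)$ for all $i$. Summing over $i$ gives $g=0$, so
$\tau(e)\le\tau(1-f)$. Letting $k\to\infty$ we get $e=0$.
\end{rem}

\section{A non-commutative Stein principle}\label{s4}

By Remark \ref{counter}, Stein's principle cannot be deduced from a maximal
form of Nikishin's theorem. We prove it directly by extrapolation. Let $G$ be
a compact metrizable group, acting continuously on $(M,\tau)$ by trace
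preserving automorphisms $\alpha_g$. We assume that the action is ergodic,
that is,
\begin{equation}\label{erg}
\int_G\alpha_g(y)\,dg=\tau(y)1\qquad(y\in M).
\end{equation}
The basic example is the action of $\mathbb T^d$ on a quantum torus, for which
the $T_n$ below are Fourier multipliers.

\begin{thm}\label{stein}
Let $1\le p\le2$, and let $T_n$ be bounded operators on $L_p(\tau)$ commuting
with the action. Assume that $(T_nx)$ converges almost uniformly for each
$x\in L_p(\tau)$, or merely that $D_c(\{T_nx\},\lambda)\to0$ as
$\lambda\to\infty$. Then there is $C$ such that
\[
D_c(\{T_nx\}_{n\ge1},\lambda)\le C\lambda^{-p}\|x\|_p^p
\qquad(x\in L_p(\tau),\ \lambda>0).
\]
\end{thm}

\begin{proof}
Let $K=96$ and $\vp=1/(16K^2)$. By Lemma \ref{ban} (i) there is $R$ such that
$D_c(\{T_nx\}_{n\le m},R/2)<\vp/2$ for all $m$ and $\|x\|_p\le1$. Fix $m$, and
let $n\le m$ from now on. The best constant $C_*$ in the desired inequality is
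then finite. By Lemma \ref{ban} (ii) it is enough to prove that
$C_*<4(6R)^p/\vp$. Assuming the contrary, we will show that $C_*\le C_*/2$.

Let $\|x\|_p=1$, $\lambda>0$, $y_n=T_nx$ and $\delta=C_*\lambda^{-p}/2$. We
must show that $D_c(\{y_n\},\lambda)\le\delta$, so we may assume $\delta<1$.
Choose an integer $k$ with $1/\delta\le k\le2/\delta$. As in \cite{St}, take
$g_1,\dots,g_k$ independent, uniform in $G$ and independent of the signs, and
put
\[
S=\sum_{i\le k}\vp_i\alpha_{g_i}(x),\qquad S_i=S-\vp_i\alpha_{g_i}(x),\qquad
\eta=R(k/\vp)^{1/p}.
\]
Our assumption on $C_*$ gives $\eta\le\lambda/6$.

Since $L_p(\tau)$ has type $p$, both $\E\|S\|_p^p$ and $\E\|S_i\|_p^p$ are at
most $k$. By Markov's inequality and the choice of $R$, there is a random
projection $f$ such that
\[
\|T_n(S)f\|\le\eta\quad\text{for all }n,\qquad\E\,\tau(1-f)\le2\vp .
\]
(To make $f$ measurable, approximate $S$ by a simple function and remove the
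error with spectral projections.) For the same reason, the projections
$P_{n,i}=1_{[0,\eta]}(|T_n(S_i)^*|)$ satisfy $\E\,\tau(1-P_{n,i})\le2\vp$.
They do not depend on $g_i$, so by \eqref{erg}
\begin{equation}\label{indep}
\E\,\alpha_{g_i}^{-1}(1-P_{n,i})\le2\vp\,1 .
\end{equation}

We now use the unknown constant, at the higher level $K\lambda$. It provides a
projection $f_0$ with $\|y_nf_0\|\le K\lambda$ for all $n$ and
$\tau(1-f_0)\le3\delta/K$. Let $f'=f\wedge\bigwedge_i\alpha_{g_i}(f_0)$. Then
\[
\E\,\tau(1-f')\le2\vp+6/K\le1/8 .
\]
The operator $z=\alpha_{g_i}(y_n)f'=\vp_i(T_nS-T_nS_i)f'$ satisfies
$\|z\|\le K\lambda$ and $\|P_{n,i}z\|\le2\eta$. Therefore
\[
zz^*\le8\eta^2+2K^2\lambda^2(1-P_{n,i}).
\]
Apply $\alpha_{g_i}^{-1}$, take expectations, and average over $i$. With
$a=\frac1k\sum_i\E\,\alpha_{g_i}^{-1}(f')$, we obtain from \eqref{indep}
\[
y_nay_n^*\le8\eta^2+4K^2\vp\lambda^2\le\lambda^2/2 .
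\]
Let $q=1_{[0,1/2)}(a)$ and $s=\tau(q)$. Then $\|y_n(1-q)\|\le\lambda$ for all
$n$. By Cauchy--Schwarz and \eqref{erg},
\[
\frac s2\le\tau(q(1-a))
=\E\,\tau\Big((1-f')\,\frac1k\sum_i\alpha_{g_i}(q)\Big)
\le8^{-1/2}(s^2+s/k)^{1/2}.
\]
Hence $s\le1/k\le\delta$, as required.
\end{proof}

\begin{prb}
Does Theorem \ref{stein} remain true with $D$ in place of $D_c$, in both the
hypothesis and the conclusion?
\end{prb}

By Theorem \ref{pos}, the answer is yes for positive maps.

\section{Appendix}\label{app}

We prove Step \ref{st2}. The functional $F$ of Step \ref{st3} may now be
infinite. We replace it by the logarithm of a determinant, which changes only
by $O(\vp)$ when $Z$ is dilated by a fixed factor, however large its value.
The price is that strict convexity is lost: weight can be moved freely between
the left and the right density. To compensate, we take the density from a
second problem in which the left side costs half as much. The comparison of
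the two problems is modelled on the uncrossing of minimal vertex covers in a
bipartite graph, with \eqref{rule} in place of unions and intersections.

In the two lemmas, $Z$ is a finite set of self-adjoint elements of $M$, and
``invertible'' means invertible in $M$. For invertible $a\in\cD$ let
$\ell(a)=-\tau(\log a)$. For $\theta\in\{1/2,1\}$ put
\[
\Lambda_\theta(Z)=\inf\{\theta\ell(a)+\ell(b):
a,b\in\cD\text{ invertible, }(a,b)\text{ controls }Z\}.
\]
Given $\kappa\ge1$, let $\mu=\log(1+\kappa)$ and
\[
\varphi(s)=\log\frac{1+(s:\kappa)}{1+(1:\kappa)},\qquad
s:\kappa=\frac{s\kappa}{s+\kappa},\quad 0\le s\le\infty .
\]
This function is increasing, it vanishes at $1$, and its oscillation is $\mu$.
For $a,a'\in\cD$ define
\[
H(a,a')=\begin{cases}
\tau\,\varphi(a'^{-1/2}aa'^{-1/2})&\text{if $a'$ is invertible,}\\
\tau\,\varphi\big((a^{-1/2}a'a^{-1/2})^{-1}\big)&\text{if $a$ is invertible,}
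\end{cases}
\]
with the convention $1/0=\infty$. The two formulas agree when both apply.

A perturbation whose support has trace at most $\delta$ changes a distribution
function by at most $\delta$. Consequently:
\begin{equation}\label{rank}
\begin{minipage}{0.85\textwidth}
if one argument of $H$ is invertible, and the other is changed by an operator
whose support has trace at most $\delta$, then $H$ changes by at most
$\delta\mu$.
\end{minipage}
\end{equation}

The first lemma interpolates between two pairs of densities, using means in
the sense of \cite{KA} that move a density only by a bounded factor.

\begin{lem}\label{move}
Let $(a,b)$ and $(a',b')$ be pairs in $\cD$ controlling $Z$, with $a,b$
invertible. Then $Z$ is controlled by a pair of invertible
$\tilde a,\tilde b\in\cD$ such that
\[
\ell(\tilde a)=\ell(a)+H(a,a'),\qquad\ell(\tilde b)=\ell(b)-H(b',b).
\]
\end{lem}

\begin{proof}
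Parallel sums with one invertible term are norm continuous, and $Z$ is
bounded. So \eqref{rule} remains valid when only one of the two pairs is
invertible. Apply it to $(a',b')$ and $(a/\kappa,\kappa b)$, and then to the
resulting pair and $(a,b)$. With $c=1+(1:\kappa)$, we find that $Z$ is
controlled by
\[
\tilde a=c\,\big(a:(a'+a/\kappa)\big),\qquad
\tilde b=c^{-1}\big(b+(b':\kappa b)\big).
\]
Both expressions are increasing in their two arguments and equal $1$ when
these equal $1$. So $\tilde a,\tilde b\in\cD$. Moreover
\[
a^{-1/2}\tilde aa^{-1/2}=\exp\big(-\varphi((a^{-1/2}a'a^{-1/2})^{-1})\big),
\quad b^{-1/2}\tilde bb^{-1/2}=\exp\varphi(b^{-1/2}b'b^{-1/2}).
\]
The formulas follow since the Fuglede--Kadison determinant is multiplicative.
\end{proof}

From now on $\gamma=2^{1/r}$, and $C$ denotes constants that depend only on
$r$.

\begin{lem}\label{small}
Assume $D(Z,1/(2\gamma))<\vp$. Then $\Lambda_1(Z)<\infty$, and:
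\begin{itemize}
\item[\rm(i)] if $(a,b)$ attains $\Lambda_\theta(Z)$ up to $\vp$, then
$\tau(1-a)\le25\vp$ and $\tau(1-b)\le25\vp$;
\item[\rm(ii)] $\Lambda_1(\gamma Z)\le\Lambda_1(Z)+C\vp$;
\item[\rm(iii)] if $k\in\mathbb N$ and $\|y\|\le\gamma^k$ for all $y\in Z$,
then $\Lambda_1(Z)\le kC\vp$.
\end{itemize}
\end{lem}

\begin{proof}
We prove (i) and (ii) assuming that the infimum in question is finite. Then
(iii), and hence finiteness, follow by applying (ii) successively to
$\gamma^{-k}Z,\dots,\gamma^{-1}Z$, because $\Lambda_1(\gamma^{-k}Z)=0$. Let
$f$ be a projection with $\tau(1-f)<\vp$ and $\|fyf\|\le1/(2\gamma)$ on $Z$.
The pair $(f,f)$ controls $Z$.

(i) Take $\kappa=1$. Apply Lemma \ref{move} to $(a,b)$ and to $(b,a)$, each
time with $(f,f)$ as the second pair. Near optimality gives
\[
H(f,b)\le\theta H(a,f)+\vp,\qquad\theta H(f,a)\le H(b,f)+\vp .
\]
Since $H(a,1)\le0$, \eqref{rank} gives $H(a,f)\le\vp\log2$, and likewise for
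$b$. Using \eqref{rank} again, both $H(1,a)$ and $H(1,b)$ are at most
$(2+3\log2)\vp$. This proves (i), because for $0<t\le1$
\[
\varphi(1/t)=\log\frac{2(2+t)}{3(1+t)}\ge\frac{1-t}6 .
\]

(ii) Let $(a,b)$ attain $\Lambda_1(Z)$ up to $\vp$, and put $A=a^{-1}$,
$B=b^{-1}$. Let $g=f\wedge1_{[1,2]}(A)\wedge1_{[1,2]}(B)$ and $q=1-g$. By (i),
$\tau(q)\le101\vp$. With $\sigma=6\gamma$ set
\[
\tilde A=A+\sigma^2qAq,\qquad\tilde B=B+\sigma^2qBq .
\]
For $y\in Z$ and vectors $\xi,\zeta$, the decomposition $y=gyg+qy+gyq$ gives
\begin{align*}
|\langle y\zeta,\xi\rangle|
&\le\frac1{2\gamma}\|\xi\|\|\zeta\|+\|A^{1/2}q\xi\|\|B^{1/2}\zeta\|
+\sqrt2\,\|\xi\|\|B^{1/2}q\zeta\|\\
&\le\gamma^{-1}\|\tilde A^{1/2}\xi\|\|\tilde B^{1/2}\zeta\| .
\end{align*}
So $(\tilde A^{-1},\tilde B^{-1})$ controls $\gamma Z$. Now
$qAq\le2A+2gAg\le6A$, and the support of $A^{-1/2}qAqA^{-1/2}$ has trace
$\tau(q)$. Hence
$\ell(\tilde A^{-1})\le\ell(a)+\tau(q)\log(1+6\sigma^2)$, and likewise for
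$b$.
\end{proof}

Finally we recall the shorted operator \cite{AT}. Let $a\in\cD$ be invertible,
and let $f=1-q$ be a projection with $\tau(q)<\infty$. Put
\[
a_f=a-aq(qaq)^{-1}qa ,
\]
the inverse being taken in $qMq$. Then $a_f\in\cD$, $a_f=fa_ff\le a$, and the
support of $a-a_f$ has trace $\tau(q)$. If $E,E'$ are projections above $f$
and $(a,b)$ controls $EZE$, then $(a_f,b_f)$ controls $E'ZE'$.

\begin{proof}[Proof of Step \ref{st2}]
By homogeneity let $\lambda=1/(2\gamma)$. Then Lemma \ref{small} applies to
every bounded compression of an admissible set. Put $\delta=\vp/100$, and for
admissible $Z$ define
\[
\Gamma(Z)=\inf\{\Lambda_1(EZE): E\text{ a projection},\
\tau(1-E)<\delta,\ EZE\subset M\}.
\]
Since $\omega(\gamma^k)<\delta$ for some $k$, Lemma \ref{small} (iii) shows
that $\sup\Gamma<\infty$. The size of this supremum will not matter. Choose an
admissible $Z_0$ with $\Gamma(Z_0)>\sup\Gamma-\vp$, and a projection $E_0$
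with $\tau(1-E_0)<\delta$ and $E_0Z_0E_0\subset M$. Let $(a,b)$ attain
$\Lambda_{1/2}(E_0Z_0E_0)$ up to $\vp$, and put
\[
e=1_{[1/2,1]}(a).
\]
By Lemma \ref{small} (i), $\tau(1-a)\le25\vp$ and $\tau(1-e)\le50\vp$.

Let $Z$ be any admissible set and $W=Z_0\cup Z$. Then $W/\gamma$ is
admissible, so $\Gamma(W/\gamma)<\Gamma(Z_0)+\vp$. Hence there is $E$ with
$\tau(1-E)<\delta$ and $EWE\subset M$ such that
\[
\Lambda_1(EWE/\gamma)<\Gamma(Z_0)+\vp\le\Lambda_1(EZ_0E)+\vp .
\]
By Lemma \ref{small} (ii), $EWE$ is controlled by an invertible pair $(a',b')$
in $\cD$ with
\begin{equation}\label{near}
\ell(a')+\ell(b')\le\Lambda_1(EZ_0E)+C\vp .
\end{equation}

We compare $(a,b)$ with $(a',b')$. Let $f=E\wedge E_0$, so that
$\tau(1-f)<2\delta$, and let $\kappa\ge1$ be arbitrary for the moment. Apply
Lemma \ref{move} to the set $E_0Z_0E_0$ and the pairs $(a,b)$, $(a'_f,b'_f)$.
By the choice of $(a,b)$,
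\[
H(b'_f,b)\le\tfrac12H(a,a'_f)+\vp .
\]
Apply it also to the set $EZ_0E$ and the pairs $(b',a')$, $(b_f,a_f)$. By
\eqref{near},
\[
H(a_f,a')\le H(b',b_f)+C\vp .
\]
By \eqref{rank}, removing a subscript $f$ changes $H$ by at most $2\delta\mu$.
The two inequalities therefore give
$H(a,a')\le\frac12H(a,a')+7\delta\mu+C\vp$, that is,
\begin{equation}\label{absorb}
H(a,a')\le14\delta\mu+C\vp .
\end{equation}

We have $H(a,a')=\tau\varphi(s)$, where $s=a^{1/2}a'^{-1}a^{1/2}\ge a$. Now
$\varphi(t)\ge t-1$ on $[0,1]$, $\varphi\ge0$ on $[1,\infty)$, and
$\varphi\ge\mu-\log4$ on $[\kappa,\infty)$. Also
$\tau((1-s)_+)\le\tau(1-a)\le25\vp$. Thus \eqref{absorb} implies
\[
(\mu-\log4)\,d(s,\kappa)\le14\delta\mu+C\vp .
\]
Recall that $\vp=100\delta$. We can therefore fix $\kappa$, depending only on
$r$, so that $d(s,\kappa)\le15\delta$. The pair $(b',a')$ also controls $EWE$
and satisfies \eqref{near}. So the same bound holds for
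$s'=a^{1/2}b'^{-1}a^{1/2}$.

Let $g$ be the infimum of $1_{[0,\kappa]}(s)$, $1_{[0,\kappa]}(s')$ and the
projection onto the kernel of $(1-E)a^{1/2}$. Then $\tau(1-g)\le31\delta$, and
for $y\in Z$
\[
\|ga^{1/2}ya^{1/2}g\|=\|ga^{1/2}EyEa^{1/2}g\|
\le\|a'^{-1/2}a^{1/2}g\|\,\|b'^{-1/2}a^{1/2}g\|\le\kappa .
\]
By \eqref{basic} with $c=a^{-1/2}e$, we get $D(eZe,2\kappa)\le31\delta$. The
projection $e$ does not depend on $Z$, so
$\omega_e(2\kappa)\le31\delta<\vp/2$. This is Step \ref{st2} with
$L=4\gamma\kappa$.
\end{proof}

\end{document}
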